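\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\TA}{\widetilde{\mathcal{A}}}
\newcommand{\THol}{\widetilde{\mathrm{Hol}}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

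\title{Leaves of the isoholonomic foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the global structure of the isoholonomic foliation on strata of affine surfaces having more cone points than their genus, with arbitrary complex orders. We show that each mapping class group orbit of complex framings, outside an explicit countable set, is carried by exactly one leaf. With one more cone point, the corresponding fibers of the holonomy map are connected in Teichm\"uller space. When there are enough cone points, no framings need to be excluded. We deduce that the closure of such a leaf is a real-analytic suborbifold, described by the closure of its holonomy group, and that the foliation is ergodic on it. The main tool is a Lefschetz theorem for the integrals of several holomorphic one-forms.
\end{abstract}

\section{Introduction}

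Let $X$ be a closed Riemann surface of genus $g$, and let $\nabla$ be a meromorphic connection on its cotangent bundle with at most simple poles along $C=\{c_1,\dots,c_n\}$. The triple $(X,C,\nabla)$ is an \emph{affine surface}: primitives of flat one-forms are charts on $X\setminus C$ which differ by maps $z\mapsto az+b$. The \emph{order} of the cone point $c_j$ is $m_j=-\Res_{c_j}\nabla$. The orders may be any complex numbers with sum $2g-2$.

The multipliers $a$ obtained by continuing a chart around closed curves form the \emph{holonomy group}, a subgroup of $\bC^*$. Translation surfaces, $k$-differentials, flat cone surfaces and dilation surfaces are the cases in which this group is trivial, finite, unitary and positive, respectively.

Fix $g\geq2$ and $\mu=(m_1,\dots,m_n)$. Write $n^*$ for the number of nonzero orders and $\Lambda\subset\bC$ for the additive group they generate. Let $\TA(\mu)$ be the space of affine surfaces with orders $\mu$, marked by a pointed surface $(\Sigma,S)$. Its quotient by the pure mapping class group $\Mod$ is the stratum $\cA(\mu)$.

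\paragraph{The isoholonomic foliation.}
An immersed closed curve $\gamma$ in $X\setminus C$ has a complex turning number $\tau(\gamma)$, and its holonomy is $e^{2\pi i\tau(\gamma)}$. These numbers form the \emph{framing} of the surface. This is a homomorphism $\tau\colon H_1(T^1(\Sigma\setminus S);\bZ)\to\bC$ with value $1$ on the circle fiber and $m_j+1$ on a small loop around the $j$th puncture. Fix $2g$ immersed curves in $\Sigma\setminus S$ forming a basis of $H_1(\Sigma;\bZ)$. Evaluation on these curves identifies the set of such homomorphisms with $H=H^1(\Sigma;\bC)$. We obtain the framed holonomy map
\[
\THol\colon\TA(\mu)\to H,
\]
which is equivariant for an affine action of $\Mod$ on $H$.

Apisa, Bainbridge and Wang \cite{ABW}, extending a theorem of Veech \cite{Veech}, showed that $\THol$ is a submersion except at finite-area translation surfaces. The complement $\cA^\circ(\mu)\subset\cA(\mu)$ of these surfaces therefore carries the \emph{isoholonomic foliation}. Its leaves are the images of the connected components of fibers of $\THol$, and they have complex dimension $2g-3+n$.

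This local description does not say when two surfaces lie on the same leaf, or how a leaf is distributed in its stratum. We address both questions when $n^*>g$.

\paragraph{The fibers of holonomy.}
Call a framing \emph{resonant} if all of its values lie in $\bZ+\Lambda$. Equivalently, the holonomy group is generated by the holonomies around the cone points. There are countably many resonant framings. For integral $\mu$, they are the framings with trivial holonomy.

\begin{thm}\label{T:fibers}
Suppose that $n^*\geq g+2$, or that $n^*=g+1$ and no two nonzero orders sum to zero. Then the fiber of $\THol$ over every non-resonant framing is nonempty and connected. If $n^*\geq2g+5$, then every fiber is nonempty and connected.
\end{thm}

In particular, the monodromy group in $\Mod$ of the corresponding leaf is the full stabilizer of its framing. In the moduli space, fewer cone points are needed.

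\begin{thm}\label{T:transfer}
Suppose that $n^*>g$ and $\tau$ is non-resonant, or that $n^*>2g$ and $\tau$ is arbitrary. Then the surfaces in $\cA(\mu)$ which have framing $\tau$ for some marking form exactly one leaf.
\end{thm}

Resonance cannot be ignored. For $g=2$ and $\mu=(\frac32,\frac32,-\frac12,-\frac12)$, the resonant framings form a single $\Mod$-orbit, by Lemma~\ref{L:periods} below. The corresponding surfaces are the quadratic differentials of type $(3,3,-1,-1)$ up to scale, and this stratum is disconnected \cite{Lanneau}. The bound $n^*>2g$ is thus sharp in genus two.

\paragraph{Leaf closures.}
Theorem~\ref{T:transfer} converts the dynamics of the foliation into the dynamics of an affine group action, to which Ratner's theorem applies. For a closed subgroup $G\subset\bC^*$, let $\cA_G\subset\cA^\circ(\mu)$ be the locus of surfaces whose holonomy group is contained in $G$. When nonempty, it is a real-analytic suborbifold of real codimension $2g(2-\dim_\bR G)$.

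\begin{thm}\label{T:closures}
Let $L$ be a leaf as in Theorem~\ref{T:transfer}, and let $G$ be the closure of its holonomy group. The closure $\overline L$ of $L$ in $\cA^\circ(\mu)$ is a real-analytic suborbifold, described as follows.
\begin{enumerate}[label=(\alph*)]
\item If $\mu$ is rational and $G=S^1\times\kappa^\bZ$ with $\kappa>1$, then $\overline L$ is a real hypersurface in $\cA_G$. It is locally a level set of the cup product $\Re\tau\cup\Im\tau$.
\item In all other cases, $\overline L$ is a connected component of $\cA_G$.
\end{enumerate}
The foliation is ergodic on $\overline L$ with respect to its Lebesgue measure class.
\end{thm}

Thus $L$ is closed exactly when its holonomy group is discrete, and dense exactly when its holonomy group is dense.

\begin{cor}\label{C:ergodic}
If $n^*>g$, the isoholonomic foliation of $\cA^\circ(\mu)$ is ergodic. If moreover $\mu$ is real, then so is Veech's foliation of the locus of flat surfaces. If $n^*>2g$ and $\Lambda$ is dense in $\bC$, then every leaf is dense.
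\end{cor}

\paragraph{A Lefschetz theorem.}
On a fixed Riemann surface, moving the cone points changes the framing, modulo holomorphic one-forms, by a sum of Abel--Jacobi maps with weights $m_j$. For irrational $\mu$ this map is transcendental and not proper, and its critical values may be dense. The next theorem controls its fibers.

Let $Y$ be a connected smooth projective variety, $D\subset Y$ a possibly empty divisor, and $\Psi\colon Y\to\mathbf A$ a morphism to an abelian variety. Let $\ell\colon\Lie\mathbf A\to\bC^g$ be linear. The $\bC^g$-valued one-form $\alpha=\Psi^*d\ell$ has a primitive $\Phi\colon\widehat Y\to\bC^g$ on the cover defined by the kernel of $\Psi_*\colon\pi_1(Y)\to\pi_1(\mathbf A)$. The universal cover $\widetilde Y$ of $Y\setminus D$ maps to $\widehat Y$, and we write $\widetilde Y_w$ for its fiber over $w\in\bC^g$.

\begin{thm}\label{T:lefschetz}
Suppose that
\begin{enumerate}[label=(\alph*)]
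\item $\ell$ is surjective on the Lie algebra of every nonzero abelian subvariety;
\item $\alpha$ has rank $g$ outside a subvariety of $Y$ of codimension at least two;
\item the restriction of $\alpha$ to each component of $D$ has generic rank $g$.
\end{enumerate}
Then $\Phi$ is surjective, and $\widetilde Y_w$ is nonempty and connected for almost every $w$. For every $w$ and every neighborhood $O$ of $\Phi^{-1}(w)$ in $\widehat Y$, any two points of $\widetilde Y_w$ are joined by a path in $\widetilde Y$ which projects into $O$.
\end{thm}

We apply this with $Y=X^n$. To deform a path from a neighborhood of a fiber into the fiber itself, we let the complex structure of $X$ vary. The submersion theorem of \cite{ABW} makes this possible, even where cone points collide.

\paragraph{Connections to previous work.}
In genus one, Ghazouani and Pirio \cite{GP1,GP2} made Veech's foliation explicit and studied its leaves. Ghazouani \cite{Ghazouani} studied the mapping class group action on affine representations and their realization by branched structures. Leaves with finite holonomy are projectivized components of strata of $k$-differentials, whose classification was completed by Apisa and Aygun \cite{AA}. For holomorphic translation surfaces, Calderon and Salter \cite{CS} identified the monodromy of a non-hyperelliptic component with the stabilizer of its framing when $g\geq5$. We know of no published classification of leaves with infinite holonomy, or of their closures, in genus at least two.

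The plan of proving connectedness of fibers and then transferring Ratner's theorem is that of Calsamiglia, Deroin and Francaviglia \cite{CDF} for the isoperiodic foliation, where the homogeneous dynamics is due to Kapovich \cite{Kapovich}. See Winsor \cite{Winsor} for recent results on strata. The connectedness proof in \cite{CDF} uses degeneration and induction on the genus, whereas our curves remain smooth.

For a single one-form, Theorem~\ref{T:lefschetz} is close to the Lefschetz theorem of Simpson \cite{Simpson}. A version for two forms was considered by Katzarkov \cite{Katzarkov}. The formulation with neighborhoods follows the connectedness theorems in \cite{FL}. Our proof combines a transcendence theorem of Ax \cite{Ax} with local versions of the arguments of Zariski--van Kampen and of Nori \cite[Lemma 1.5]{Nori}.

Our method needs more than $g$ cone points of nonzero order. We do not treat strata with $n^*\leq g$, or the isoresidual foliation of \cite{ABW}.

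\section{Collisions of cone points}\label{sec:collisions}

In this section, we extend $\THol$ across the locus where cone points collide and relate its fibers to the Abel--Jacobi map.

Write $\Omega(X)\subset H$ for the space of holomorphic one-forms, and $H_A=H^1(\Sigma;A)$ for an abelian group $A$. The set of resonant framings is $H_{\bZ+\Lambda}$. We use three facts from \cite{ABW}.
\begin{enumerate}[label=(F\arabic*)]
\item The affine structures on $X$ with given cone points and orders form an affine space over $\Omega(X)$. These spaces form a holomorphic affine bundle over Teichm\"uller space \cite[Theorems 1.1 and 2.8]{ABW}.
\item Adding a one-form $\theta$ to $\nabla$ changes $\tau(\gamma)$ by $-\frac1{2\pi i}\int_\gamma\theta$ \cite[Proposition 2.9]{ABW}.
\item On every stratum, $\THol$ is a submersion at each surface which is not a finite-area translation surface, that is, which has no nonzero flat holomorphic one-form \cite[Theorem 1.5]{ABW}.
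\end{enumerate}

\paragraph{Extending the framing.}
Let $\cX\to\cT_g$ be the universal curve over Teichm\"uller space, and let $\cX^n$ be its $n$th fiber power. We write $\Delta$ for the union of the diagonals $c_i=c_j$, and also for its preimage in any space over $\cX^n$. The universal cover of $\cX^n\setminus\Delta$ is $\cT_{g,n}$, with deck group contained in $\Mod$. The fiber of $\cT_{g,n}$ over $X\in\cT_g$ is the universal cover of $X^n\setminus\Delta$.

Let $\cY_0\to\cX^n$ be the space of triples $(X,c,\nabla)$ in which $\nabla$ has order $\sum_{c_j=x}m_j$ at each $x\in X$. This is a holomorphic affine bundle. To see this locally, choose a family of connections $\nabla_0$ with a single cone point $p$ distinct from the $c_j$. Let $\theta_{c,p}$ be the normalized differential of the third kind with residues $1$ at $c$ and $-1$ at $p$. The connections in question are then
\begin{equation}\label{E:chart}
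\nabla=\nabla_0-\sum_jm_j\theta_{c_j,p}+\omega,\qquad\omega\in\Omega(X).
\end{equation}
The universal cover of $\cY_0\setminus\Delta$ is $\TA(\mu)$.

\begin{lem}\label{L:periods}
The form $d\THol$ descends to $\cY_0\setminus\Delta$ and extends to a closed holomorphic $H$-valued one-form on $\cY_0$. Its period on a loop along which each $c_j$ traverses $\gamma_j$ is, up to a universal sign, Poincar\'e dual to $\sum m_j[\gamma_j]$. In particular, every translation of $H$ by an element of $H_\Lambda$ is induced by $\Mod$.
\end{lem}

\begin{proof}
Near a point of $\cY_0$, represent our basis of $H_1(\Sigma;\bZ)$ by immersed curves $a_i$ avoiding the cone points. Their turning numbers are holomorphic functions by \eqref{E:chart} and (F2). Another choice of curves changes these functions by constants in $\bZ+\Lambda$. Their differentials therefore define a global form, which agrees with $d\THol$ off $\Delta$.

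When a cone point of order $m$ crosses $a_i$, the turning number of $a_i$ jumps by $\pm m$, by (F2) and the Residue Theorem. The period on a loop is minus the sum of these jumps.
\end{proof}

Let $\cV\to\cX^n$ be the cover defined by the kernel of $(\gamma_j)\mapsto\sum m_j[\gamma_j]$, and let $\cY\to\cV$ be the pullback of $\cY_0$. By Lemma~\ref{L:periods}, $\THol$ descends and extends to a holomorphic map $h\colon\cY\to H$. The coordinates of $h(y)$ agree with turning numbers on $y$ modulo $\bZ+\Lambda$. Hence
\begin{equation}\label{E:resonant}
h(y)\text{ is resonant whenever }y\text{ is a translation surface.}
\end{equation}

\paragraph{The Abel--Jacobi map.}
Let $\cV_X$ be the fiber of $\cV$ over $X$. By (F1) and (F2), the class of $h$ modulo $\Omega(X)$ defines a map
\[
\Phi_X\colon\cV_X\to H/\Omega(X),
\]
which depends holomorphically on $X$. We identify the target with $\Omega(X)^*$ by the cup product.

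\begin{lem}\label{L:abel}
Up to a universal sign, $\langle d\Phi_X,\omega\rangle=\sum_jm_j\,\mathrm{pr}_j^*\omega$ for all $\omega\in\Omega(X)$.
\end{lem}

\begin{proof}
Move each $c_j$ a short distance to $c_j'$. By \eqref{E:chart} and (F2), $h$ changes by $\frac1{2\pi i}\sum m_j[\theta_{c_j',c_j}]$ modulo $\Omega(X)$. The reciprocity law for differentials of the first and third kinds gives $[\theta_{c',c}]\cup[\omega]=\pm2\pi i\int_c^{c'}\omega$.
\end{proof}

Put $\cY_\tau=h^{-1}(\tau)$. By (F1) and (F2), projection identifies $\cY_\tau$ with the analytic subset of $\cV$ whose part over $X$ is $\Phi_X^{-1}([\tau])$. We use this identification throughout. The fiber $\THol^{-1}(\tau)$ is then the preimage of $\cY_\tau\setminus\Delta$ in $\cT_{g,n}$.

\paragraph{Retraction onto a fiber.}
Let $\cY_\tau^\circ\subset\cY_\tau$ be the open subset obtained by removing the finite-area translation surfaces. By \eqref{E:resonant}, $\cY_\tau^\circ=\cY_\tau$ when $\tau$ is non-resonant.

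\begin{lem}\label{L:retract}
The set $\cY_\tau^\circ$ is a complex manifold of dimension $2g-3+n$, in which $\Delta$ is nowhere dense. There are a neighborhood $O$ of $\cY_\tau^\circ$ in $\cV$ and a homotopy $\rho_t\colon O\to\cV$ from the inclusion to a retraction onto $\cY_\tau^\circ$. Each $\rho_t$ fixes $\cY_\tau^\circ$ and maps $O\setminus\Delta$ into $\cV\setminus\Delta$.
\end{lem}

\begin{proof}
Suppose that $y\in\cY$ is not a finite-area translation surface. In each cluster of colliding points, take the differences between the local coordinate of one point and those of the others. Call this tuple of functions $u$. It is a submersion near $y$, and the branches of $\Delta$ are given by linear equations in $u$.

The locus $u=0$ is locally a stratum of affine surfaces with fewer cone points. The restriction of $h$ to it is a submersion by (F3), so $(h,u)$ is a submersion at $y$. This proves the first claim. It also shows that constant vector fields on $H$ lift locally to vector fields tangent to every branch of $\Delta$. A partition of unity gives such lifts on the set of all these $y$, depending linearly on the vector.

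For $z\in\cV$, let $\sigma(z)$ be the point of $\cY$ over $z$ at which $h$ is closest to $\tau$ in a fixed Euclidean norm. Flow $\sigma(z)$ for time $t$ along the lift of the constant field $\tau-h(\sigma(z))$, and let $\rho_t(z)$ be the image in $\cV$. For $z\in\cY_\tau^\circ$ this field is zero, so the flow exists up to time one for all $z$ in a neighborhood of $\cY_\tau^\circ$. It preserves $\Delta$ and its complement.
\end{proof}

\section{The Lefschetz theorem}\label{sec:lefschetz}

In this section, we prove Theorem~\ref{T:lefschetz}. We first construct small open sets on which almost every fiber is connected. Compactness of $Y$ makes their size uniform, and this lets us transport components of fibers across $\bC^g$.

Let $E=\Lie\mathbf A$, and write $\widehat W=\exp^{-1}(W)\subset E$ for any subvariety $W\subset\mathbf A$. The map $\Psi$ lifts to a proper map $\widehat\Psi\colon\widehat Y\to E$, and we may take $\Phi=\ell\circ\widehat\Psi$. We continue to write $D$ for its preimage in $\widehat Y$, and $\Phi$ for the induced map on $\widetilde Y$. A subscript $w$ denotes the fiber of $\Phi$ over $w$.

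\paragraph{Dimensions of fibers.}
We use the following form of Ax's theorem \cite{Ax}. Let $U\subset E$ be an irreducible analytic germ, and let $\mathbf B$ be the smallest abelian subvariety having a translate which contains $\exp U$. Then
\[
\dim\overline U+\dim\overline{\exp U}\geq\dim U+\dim\mathbf B,
\]
where the bars denote Zariski closures.

\begin{lem}\label{L:ax}
For every subvariety $W\subset\mathbf A$, the fibers of $\ell$ on $\widehat W$ have dimension at most $\max(0,\dim W-g)$.
\end{lem}

\begin{proof}
Let $U$ be an irreducible germ of positive dimension in a fiber. Then $\mathbf B\neq0$, and $U$ lies in a translate of $\Lie\mathbf B\cap\ker\ell$. By hypothesis (a), $\dim\overline U\leq\dim\mathbf B-g$. Ax's theorem gives $\dim W\geq\dim U+g$.
\end{proof}

\paragraph{Boxes.}
For $z\in\widehat Y$, let $K(z)$ be the connected component of $z$ in its fiber under $\widehat\Psi$. It is compact, and $\Phi$ is constant on it. A \emph{sheet} of a connected open set $N\subset\widehat Y$ is a component of its preimage in $\widetilde Y$. Each sheet is a covering space of $N\setminus D$.

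\begin{definition}
A \emph{box} is a connected, relatively compact open set $N\subset\widehat Y$ with the following properties. It is a union of sets $K(z)$, its image $\Phi(N)$ is open, and for almost every $w\in\Phi(N)$, every sheet of $N$ has a nonempty connected fiber over $w$. The remaining $w\in\Phi(N)$ are \emph{exceptional} for $N$.
\end{definition}

\begin{prop}\label{P:box}
Every neighborhood of $K(z)$ contains a box containing $z$.
\end{prop}

\begin{proof}
Let $W=\Psi(Y)$ and $d=\dim W\geq g$. Choose a proper subvariety $W_1\subset W$ such that $W\setminus W_1$ is smooth, $d\ell$ has rank $g$ on it, and $\Psi$ is a submersion over it. By generic topological triviality \cite[Corollaire 5.1]{Verdier}, we may also arrange that $Y\setminus D\to W$ is a fiber bundle over $W\setminus W_1$.

Translate so that $\widehat\Psi(z)=0$. By Lemma~\ref{L:ax}, $\widehat W\cap\ker\ell$ has pure dimension $d-g$. For a general linear map $p\colon E\to\bC^{d-g}$, the map $\pi=(\ell,p)$ is therefore finite from a neighborhood $U$ of $0$ in $\widehat W$ onto a neighborhood of $0$ in $\bC^d$, with $U\cap\pi^{-1}(0)=\{0\}$.

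Let $W_2\subset U$ consist of the points of $\widehat W_1$ and the points where $\pi$ is not a local biholomorphism. Near $0$, the set $\pi(W_2)$ lies in a hypersurface $Z$. If $d>g$, we can choose $Z$ not to contain $0\times\bC^{d-g}$. Indeed, $\widehat W_1\cap\ker\ell$ has dimension less than $d-g$ by Lemma~\ref{L:ax}. Off this set, $U\cap\ker\ell$ is a regular fiber of $\ell$ on which $p$ is finite, and hence generically a local biholomorphism. So $W_2\cap\ker\ell$ has dimension less than $d-g$.

Let $\Pi$ be a small polydisk about $0$, and put $q=\pi\circ\widehat\Psi$. Let $N$ be the component of $q^{-1}(\Pi)$ containing $K(z)$. The map $q$ is proper on $\widehat\Psi^{-1}(U)$, and $K(z)$ is a component of its fiber over $0$. So for small $\Pi$, the set $N$ is relatively compact in the given neighborhood, and $q\colon N\to\Pi$ is proper. It is surjective because its generic rank is $d$. Thus $\Phi(N)$ is a polydisk $B$, and $N$ is a union of sets $K(z')$.

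Over $\Pi\setminus Z$, the map $q$ is a submersion and its restriction to $N\setminus D$ is a fiber bundle. Let $\widetilde N$ be a sheet. Its part $\widetilde N^\circ$ over $\Pi\setminus Z$ is connected, being the complement of a proper analytic subset. The components of the fibers of $\widetilde N^\circ\to\Pi\setminus Z$ therefore form a connected covering space $\mathcal C$ of $\Pi\setminus Z$.

We claim that for almost every $w\in B$, this covering remains connected over the slice $\Pi_w\setminus Z$. Then $\widetilde N^\circ_w$ is nonempty and connected. It is also dense in $\widetilde N_w$ for almost every $w$, by Sard's theorem applied to a stratification of $q^{-1}(Z)$. So the claim implies that $N$ is a box.

Suppose first that $d>g$. After a linear change of $p$, Weierstrass preparation lets us choose $\Pi=\Pi'\times\{|s|<\delta\}$ arbitrarily small, with $Z$ the zero set of a reduced monic polynomial in $s$ whose roots satisfy $|s|<\delta/2$. Over the complement of the discriminant in $\Pi'$, the set $\Pi\setminus Z$ is a bundle of punctured disks with the section $s=3\delta/4$. The fundamental group of this bundle surjects onto $\pi_1(\Pi\setminus Z)$, and loops in the section become trivial there. So $\pi_1(\Pi\setminus Z)$ is generated by loops in any one of these punctured disks. For almost every $w$, the slice $\Pi_w$ contains such a disk, and the claim follows.

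Suppose next that $d=g$, so that $\Pi=B$ and $q=\Phi$. We must show that $\mathcal C$ has degree one. Let $R\subset N$ be the union of $D$ and the critical set of $\Phi$. By hypotheses (b) and (c), $R\cap\Phi^{-1}(Z)$ has codimension at least two in $N$. Each component of $Z$ thus contains a smooth point $b$ of $Z$ with
\[
\dim(R\cap N_b)<\dim Y-g.
\]
Let $T$ be a small disk transverse to $Z$ at $b$, and let $P$ be a component of $N\cap\Phi^{-1}(T\setminus\{b\})$. Its closure in $N\cap\Phi^{-1}(T)$ is an irreducible analytic set of dimension $\dim Y-g+1$ which is proper over $T$. This closure meets $N_b$ in dimension $\dim Y-g$, and so contains a point $x\in N_b\setminus R$.

Near $x$, the map $\Phi$ is a submersion. After shrinking $T$, it has a section over $T$ which passes through $x$, avoids $D$, and lies in $P$ away from $b$. This section lifts to $\widetilde N$ through any chosen preimage of one of its points. Hence every component of $\mathcal C$ over $T\setminus\{b\}$ has a section, and the meridian of $Z$ at $b$ acts trivially on $\mathcal C$. These meridians normally generate $\pi_1(B\setminus Z)$. Since $\mathcal C$ is connected, it has degree one.
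\end{proof}

\paragraph{Transport of components.}
The deck group of $\widehat Y\to Y$ acts cocompactly, changes $\Phi$ by translations, and takes boxes to boxes.

\begin{proof}[Proof of Theorem~\ref{T:lefschetz}]
By Proposition~\ref{P:box}, there are finitely many triples of boxes $N''\Subset N'\Subset N$ such that the translates of the $N''$ cover $\widehat Y$. Call the translates of these triples \emph{standard}. There are $\epsilon>0$ and a countable family of auxiliary boxes with the following properties for all standard triples.
\begin{enumerate}[label=(\arabic*)]
\item If $z\in N''$, then $\Phi(N')$ contains the $\epsilon$-ball about $\Phi(z)$.
\item If $z\in N_1'\cap N_2'$, then there is an auxiliary box $Q$ with $z\in Q\subset N_1\cap N_2$ such that $\Phi(Q)$ contains the $\epsilon$-ball about $\Phi(z)$.
\end{enumerate}
Property (1) follows from compactness. For (2), note that $K(z)\subset N_1\cap N_2$ for every $z$ in the compact set $\overline{N_1'}\cap\overline{N_2'}$. So this set is covered by relatively compact open subsets of finitely many boxes in $N_1\cap N_2$. Up to translation, only finitely many pairs occur.

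Call $w\in\bC^g$ \emph{generic} if it is not exceptional for any standard or auxiliary box. Almost every $w$ is generic.

Let $y\in\widetilde Y$, and let $w$ be generic with $|w-\Phi(y)|<\epsilon$. Choose a standard triple with $y$ lying over $N'$. The sheet of $N$ through $y$ has a connected fiber over $w$, and we let $s_y(w)\in\pi_0(\widetilde Y_w)$ be the component containing it. By (2), this fiber is nonempty and $s_y(w)$ does not depend on the triple. In particular,
\begin{equation}\label{E:sheet}
s_y(w)=s_{y'}(w)\quad\text{if $y$ and $y'$ lie in one sheet of a standard $N'$,}
\end{equation}
whenever both sides are defined. So $s_y(w)$ is locally constant in $y$. For generic $w,w'$ with $|w-w'|<\epsilon$, we obtain a map
\[
t_{w'w}\colon\pi_0(\widetilde Y_w)\to\pi_0(\widetilde Y_{w'}),\qquad[y]\mapsto s_y(w'),
\]
and $t_{ww}$ is the identity.

If $\Phi(y)$, $w$ and $w'$ are pairwise less than $\epsilon$ apart, then
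\begin{equation}\label{E:cocycle}
t_{w'w}(s_y(w))=s_y(w').
\end{equation}
To see this, choose a triple with $y$ over $N''$. By (1), the sheet of $N'$ through $y$ contains a point $y'$ over $w$. This point represents $s_y(w)$, and \eqref{E:sheet} gives \eqref{E:cocycle}.

It follows that $t_{w''w'}t_{w'w}=t_{w''w}$ for generic points pairwise less than $\epsilon$ apart. Since the generic points are dense in $\bC^g$, any closed chain of generic points with steps shorter than $\epsilon$ can be refined and then filled by small triangles with generic vertices. The composition of the maps $t$ along a chain therefore depends only on its endpoints.

Fix a generic $w_0$. For $y\in\widetilde Y$, choose a generic $w$ within $\epsilon/2$ of $\Phi(y)$ and transport $s_y(w)$ along a chain to $w_0$. By \eqref{E:sheet} and \eqref{E:cocycle}, this is a well-defined, locally constant map $\widetilde Y\to\pi_0(\widetilde Y_{w_0})$. It sends each point of $\widetilde Y_{w_0}$ to its own component. As $\widetilde Y$ is connected, $\widetilde Y_{w_0}$ is nonempty and connected. Surjectivity of $\Phi$ on $\widehat Y$ now follows from (1).

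Finally, let $w$ be arbitrary, let $y,y'\in\widetilde Y_w$, and let $O$ be a neighborhood of $\Phi^{-1}(w)$ in $\widehat Y$. Choose a generic $w_0$ within $\epsilon/2$ of $w$. By (1) and the connectedness of $\widetilde Y_{w_0}$, there are points $y=y_0,y_1,\dots,y_k=y'$ over $w$ or $w_0$ such that $y_{i-1}$ and $y_i$ lie in one sheet of a standard $N_i'$. Let $\widetilde N_i$ be the sheet of $N_i$ containing them.

For every generic $w'$ within $\epsilon/2$ of $w$, the fibers $(\widetilde N_i)_{w'}$ are connected, and consecutive ones meet by (2). The union of the $N_i$ is relatively compact, so these fibers project into $O$ when $w'$ is close enough to $w$.

By Proposition~\ref{P:box}, there are boxes $Q\subset N_1\cap O$ and $Q'\subset N_k\cap O$ containing the images of $y$ and $y'$. Take $w'$ also to lie in $\Phi(Q)\cap\Phi(Q')$ and to be exceptional for neither box. The sheet of $Q$ through $y$, the fibers $(\widetilde N_i)_{w'}$, and the sheet of $Q'$ through $y'$ then have a path-connected union, which projects into $O$.
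\end{proof}

\section{The fibers of holonomy}\label{sec:fibers}

In this section, we prove Theorems~\ref{T:fibers} and~\ref{T:transfer}. We assume throughout that $n^*>g$.

\paragraph{General curves.}
Call $X\in\cT_g$ \emph{general} if the endomorphism ring of its Jacobian $J$ is $\bZ$. The following bound is due to Ciliberto, van der Geer and Teixidor i Bigas \cite{CGT}. We include a short proof.

\begin{lem}\label{L:endo}
The curves which are not general form a countable union of analytic subsets of $\cT_g$ of codimension at least $g-1$.
\end{lem}

\begin{proof}
Let $e$ be a non-scalar endomorphism of $H_\bQ$, and let $T$ be a connected submanifold of $\cT_g$ along which $e$ preserves $\Omega(X)$. Its adjoint $e^*$ for the cup product does so as well. We may thus assume either that $e^*=e$, or that $e^*=-e$ and $e^2$ is scalar. Then $e$ is symmetric or skew for the Hodge inner product, and its eigenspaces split $\Omega(X)$ holomorphically along $T$.

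Suppose that $\omega,\omega'\in\Omega(X)$ lie in eigenspaces of $e$ on $H$ which are orthogonal for the cup product. By the Rauch variational formula, the quadratic differential $\omega\omega'$ is conormal to $T$. In the first case, this applies to all $\omega\in V$ and $\omega'\in V'$ for a nontrivial splitting $\Omega(X)=V\oplus V'$. In the second, it applies with $V=V'$ an eigenspace in $\Omega(X)$ of dimension at least $g/2$. By Hopf's lemma on bilinear maps without zero divisors, the products span a space of dimension at least $\dim V+\dim V'-1\geq g-1$.
\end{proof}

In a connected complex manifold, the complement of countably many complex submanifolds of positive codimension is dense and path-connected. In particular, this holds for the set of general curves.

Choose a basis $\lambda_1,\dots,\lambda_r$ of $\Lambda$, and write $m_j=\sum_ik_{ij}\lambda_i$ with $k_{ij}\in\bZ$. Embed $X$ in $J$, and define
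\[
\Psi\colon X^n\to J^r,\quad\Psi(c)=\Bigl(\sum_jk_{ij}c_j\Bigr)_i,
\qquad\ell(v_1,\dots,v_r)=\sum_i\lambda_iv_i.
\]
For $Y=X^n$, the cover $\widehat Y$ is $\cV_X$. By Lemma~\ref{L:abel}, $\Phi$ agrees with $\Phi_X$ up to sign and translation.

\begin{lem}\label{L:hypotheses}
If $X$ is general, Theorem~\ref{T:lefschetz} applies to $Y=X^n$ with $D=\emptyset$. Under the hypothesis of Theorem~\ref{T:fibers}, it also applies with $D=\Delta$.
\end{lem}

\begin{proof}
By Poincar\'e reducibility, every nonzero abelian subvariety of $J^r$ contains the image of a map $x\mapsto(k_1x,\dots,k_rx)$ with $0\neq k\in\bZ^r$. Since $\sum k_i\lambda_i\neq0$, hypothesis (a) holds.

The form $\alpha$ has rank less than $g$ at $c$ exactly when a nonzero holomorphic one-form vanishes at every $c_j$ with $m_j\neq0$. The canonical system has dimension $g-1$, so
\begin{equation}\label{E:critical}
\operatorname{codim}\{\operatorname{rank}\alpha<g\}\geq n^*-g+1.
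\end{equation}
This gives (b). The restriction of $\alpha$ to a diagonal is the corresponding form for the tuple in which $m_i$ and $m_j$ are replaced by their sum. Under the hypothesis of Theorem~\ref{T:fibers}, that tuple has at least $g$ nonzero entries, so \eqref{E:critical} gives (c).
\end{proof}

\paragraph{Non-resonant framings.}
For non-resonant $\tau$, the set $\cY_\tau$ is a closed complex submanifold of $\cV$. We need two facts about its projection to $\cT_g$.

\begin{lem}\label{L:meets}
If $\tau$ is non-resonant, every component of $\cY_\tau$ contains a point outside $\Delta$ which lies over a general curve.
\end{lem}

\begin{proof}
Take a point of the component, outside $\Delta$, where the projection to $\cT_g$ has maximal rank. The kernel of its derivative is $\ker\alpha$. Three distinct points impose at least two conditions on holomorphic one-forms, and $n^*\geq3$. So this kernel has dimension at most $n-2$. The image of a small neighborhood is then a submanifold of dimension at least $2g-1$, that is, of codimension at most $g-2$. By Lemma~\ref{L:endo}, it contains a general curve.
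\end{proof}

\begin{lem}\label{L:open}
If $\tau$ is non-resonant and a component of $\cY_\tau$ contains a point $z$ over a general curve $X$, then its image in $\cT_g$ contains a neighborhood of $X$.
\end{lem}

\begin{proof}
Choose base points holomorphically near $X$. The maps $\widehat\Psi$ then fit together into a proper holomorphic map from $\cV$ to a vector bundle over a neighborhood of $X$, through which the maps $\Phi_{X'}$ factor.

Let $\mathcal N$ be the component containing $K(z)$ of the preimage of a small ball about $\widehat\Psi(z)$. The compact connected set $K(z)$ lies in the given component of $\cY_\tau$. For a small enough ball, $\mathcal N$ therefore meets no other component.

Put $d=\dim\Psi(X^n)$. The image of $\mathcal N$ is an irreducible analytic subset of the ball, of dimension at least $3g-3+d$. The $g$ equations $\Phi_{X'}=[\tau]$ cut out a subset of dimension at least $3g-3+d-g$ at $\widehat\Psi(z)$. By Lemma~\ref{L:ax}, its fiber over $X$ has dimension at most $d-g$. Slicing by $d-g$ general hyperplanes gives a germ of dimension at least $3g-3$ which is finite over $\cT_g$. This germ maps onto a neighborhood of $X$, and each of its points is the image of a point of $\mathcal N\cap\cY_\tau$.
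\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:fibers} and~\ref{T:transfer} for non-resonant $\tau$]
Let $O$ and $\rho_t$ be given by Lemma~\ref{L:retract}, and let $X$ be general. Apply Theorem~\ref{T:lefschetz} with $D=\emptyset$. The set $\cY_\tau\cap\cV_X$ is nonempty, and any two of its points are joined by a path in $O$. Applying $\rho_1$ to this path shows that the set lies in a single component of $\cY_\tau$.

By Lemma~\ref{L:open}, this component is a locally constant function of the general curve $X$, and hence is constant. By Lemma~\ref{L:meets}, there are no other components. So $\cY_\tau$ is a nonempty connected manifold, and so is $\cY_\tau\setminus\Delta$. The deck group of $\cT_{g,n}\to\cV\setminus\Delta$, which is a subgroup of $\Mod$, therefore permutes the components of $\THol^{-1}(\tau)$ transitively. This proves Theorem~\ref{T:transfer}.

Now assume the hypothesis of Theorem~\ref{T:fibers}. Choose a point of $\cY_\tau\setminus\Delta$ over a general curve. Every component of $\THol^{-1}(\tau)$ contains a lift of this point. By Theorem~\ref{T:lefschetz} with $D=\Delta$, any two lifts are joined by a path in $\cT_{g,n}$ which projects into $O\setminus\Delta$. The homotopy $\rho_t$ avoids $\Delta$, so it lifts. It deforms this path into $\THol^{-1}(\tau)$ while fixing the endpoints.
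\end{proof}

\paragraph{Resonant framings.}
For resonant $\tau$, the set $\cY_\tau$ may be singular where colliding cone points produce a translation surface. With more cone points, these singularities can be avoided.

\begin{proof}[Proof of Theorem~\ref{T:transfer} when $n^*>2g$]
Let $X$ be general, and put $F=\cY_\tau\cap\cV_X$. By Theorem~\ref{T:lefschetz}, $F$ is nonempty and any two of its points are joined in every neighborhood of $F$. So $F$ is connected.

By \eqref{E:critical}, the critical set of $\Phi_X$ has codimension at least $g+2$. Hence $F$ is a local complete intersection of dimension $n-g$ which is smooth in codimension one. It is normal by Serre's criterion, and therefore irreducible.

On a diagonal, at least $2g-1$ nonzero orders remain. By \eqref{E:critical}, the fibers of $\Phi_X$ on that diagonal have codimension at least $g$ in it. So $F\not\subset\Delta$, and $F\setminus\Delta$ is nonempty and connected.

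No nonzero holomorphic one-form has $n^*$ distinct zeros. Thus $\cY_\tau\setminus\Delta$ is a manifold whose projection to $\cT_g$ is a submersion. The images of its components are open sets which partition the dense, connected set of general curves. So $\cY_\tau\setminus\Delta$ is connected, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:fibers} when $n^*\geq2g+5$]
Keep $X$ and $F$ as above. The finite-area translation surfaces in $F$ lie over the set $\mathcal S$ of $c\in X^n$ for which $\sum m_jc_j$ is the divisor of a holomorphic one-form.

We claim that the projection of $\mathcal S$ to the coordinates of nonzero order has dimension at most $n^*/2$. Suppose that these coordinates form $p$ clusters $x_1,\dots,x_p$ of nonzero total order and $q$ clusters of total order zero. Then $p+2q\leq n^*$. Along $\mathcal S$, the $x_i$ move in the kernel of $\alpha$. By Riemann--Roch and Clifford's theorem, this kernel has dimension $h^0(x_1+\dots+x_p)-1\leq p/2$. The dimension is thus at most $p/2+q$, as claimed.

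Put $k=\lfloor n^*/2\rfloor+1$, and relabel so that $m_1,\dots,m_k\neq0$. Then $\mathcal S$ projects into a proper subvariety of $X^k$, and $n^*-k\geq g+2$. For $x\in X^k$ with distinct entries, the proof of Lemma~\ref{L:hypotheses} shows that Theorem~\ref{T:lefschetz} applies to
\[
Y=\{x\}\times X^{n-k},\qquad D=Y\cap\Delta.
\]
Each component of the preimage of $Y$ in $\cV_X$ is a copy of $\widehat Y$. The fiber of $\cT_{g,n}\to\cT_{g,k}$ over each lift $\tilde x$ of $x$ is a copy of $\widetilde Y$. By surjectivity of $\Phi$, the set $F$ meets every copy of $\widehat Y$, necessarily in dimension at least $n-k-g$. In particular, $F\to X^k$ is generically a submersion.

Let $F'\subset F$ consist of $F\cap\Delta$ and the points where $F\to X^k$ is not a submersion. It is a proper analytic subset of the irreducible set $F$. For $x$ outside countably many submanifolds of positive codimension, the fiber of $F'$ over $x$ has dimension less than $n-k-g$, and $x$ is not in the image of $\mathcal S$. Call such $x$ and their lifts \emph{good}.

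By Theorem~\ref{T:lefschetz} and Lemma~\ref{L:retract}, the part of $\THol^{-1}(\tau)$ over a good $\tilde x$ lies in a single component. This part contains a point over $F\setminus F'$, so the same component meets the fibers over all nearby $\tilde x$. The good lifts form a connected set, so this component does not depend on $\tilde x$. Finally, every component of $\THol^{-1}(\tau)$ covers the connected manifold $\cY_\tau\setminus\Delta$, and so has a point over a good lift.
\end{proof}

\section{Leaf closures}\label{sec:closures}

In this section, we determine the orbit closures of $\Mod$ on the space of framings and deduce Theorem~\ref{T:closures} and Corollary~\ref{C:ergodic}.

\paragraph{The action on framings.}
Let $M$ be the group of affine maps of $H$ induced by $\Mod$. It is contained in $\Sp(2g,\bZ)\ltimes H_{\bZ+\Lambda}$ and surjects onto $\Sp(2g,\bZ)$. By Lemma~\ref{L:periods}, it contains $H_\Lambda$. Since $2g-2\in\Lambda$, the group $\Lambda$ has finite index in $\bZ+\Lambda$. Thus $\Gamma=M\cap\Sp(2g,\bZ)$ has finite index in $\Sp(2g,\bZ)$, and $M_0=\Gamma\ltimes H_\Lambda$ has finite index in $M$.

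Given a framing $\tau$, let $A\subset\bC$ be the closure of its group of values, and let $V$ be the identity component of $A$. Then $A$ is the preimage of $G$ under $z\mapsto e^{2\pi iz}$, and it contains $\bZ+\Lambda$. The framings with holonomy in $G$ form the closed $M$-invariant set $H_A$, whose components are cosets of $H_V$.

Define a real subspace $U\subset H$ as follows. If $\mu$ is rational and $A=\bR+ic\bZ$ with $c>0$, let $U=(\Im\tau)^\perp\subset H_\bR$ be the orthogonal space for the cup product. Otherwise let $U=H_V$.

\begin{prop}\label{P:orbits}
The closure of $M\tau$ is the submanifold $M(\tau+U)$, and $M$ acts ergodically on it.
\end{prop}

We use Ratner's theorem \cite{Ratner}, with the description of the orbit closure given by Shah \cite{Shah}. Let $\mathbf G$ be a connected real algebraic group defined over $\bQ$, let $\boldsymbol\Gamma$ be an arithmetic lattice, and let $\mathbf S$ be a subgroup generated by unipotent one-parameter subgroups. Let $\mathbf L$ be the identity component of the smallest $\bQ$-subgroup containing $\mathbf S$. Then $\overline{\boldsymbol\Gamma\mathbf S}=\boldsymbol\Gamma\mathbf L$, and $\mathbf S$ acts ergodically on $\boldsymbol\Gamma\backslash\boldsymbol\Gamma\mathbf L$. Consequently, if $\mathbf S$ is the stabilizer of a point $x$ in a homogeneous space of $\mathbf G$, then $\overline{\boldsymbol\Gamma x}=\boldsymbol\Gamma\mathbf Lx$ and $\boldsymbol\Gamma$ acts ergodically on this set.

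\begin{proof}[Proof of Proposition~\ref{P:orbits}]
When $U=H_V$, the set $M(\tau+U)$ is a union of components of $H_A$. In the other case, it meets each component of $H_A$ in level sets of the cup product of the real and imaginary parts. This cup product takes a discrete set of values on $M\tau$. In both cases, $M(\tau+U)$ is a closed submanifold. It therefore suffices to show that $M_0\tau$ is dense in $M_0(\tau+U)$ and that $M_0$ acts ergodically there.

A closed $H_\Lambda$-invariant set is $H_{\overline\Lambda}$-invariant, and the same is true of measurable sets up to null sets. So we may work with coefficients modulo the identity component $\overline\Lambda{}^\circ$ of $\overline\Lambda$. Write $\Sp=\Sp(2g,\bR)$.

Suppose first that $\mu$ is not real. Then $\Lambda$ maps onto a lattice in $\mathfrak t=\bC/\overline\Lambda{}^\circ$. Let $\mathbf G=\Sp\ltimes H_{\mathfrak t}$ act on $H_{\mathfrak t}$, let $\boldsymbol\Gamma$ be the image of $M_0$, and let $\mathbf S\cong\Sp$ be the stabilizer of $\tau$. The translations in $\mathbf L$ form a rational $\Sp$-submodule, so $\mathbf L=\mathbf S\ltimes H_{\mathfrak u}$ for a rational subspace $\mathfrak u\subset\mathfrak t$. The image of $\tau$ in $H_{\mathfrak t/\mathfrak u}$ is the unique fixed point of $\mathbf L$, so it is rational. The values of $\tau$ are therefore discrete in $\mathfrak t/\mathfrak u$, and $V$ lies in the preimage of $\mathfrak u$. The reverse inclusion holds because the orbit closure lies in $H_A$. This proves the claim in this case. If both $\mu$ and $\tau$ are real, the same argument applies with $\bR$ in place of $\bC$.

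It remains to treat real $\mu$ and $\tau=a+ib$ with $b\neq0$. Put $\mathfrak t=\bR/\overline\Lambda{}^\circ$. This is $\bR$ if $\mu$ is rational and zero otherwise. The group $\mathbf G=\Sp\ltimes H_{\mathfrak t}$ acts transitively on $H_{\mathfrak t}\times(H_\bR\setminus\{0\})$, by translations on the first factor only. The stabilizer $\mathbf S$ of $(a,b)$ projects isomorphically to the stabilizer $\Sp_b$ of $b$, which is generated by unipotent one-parameter subgroups. The $\Sp_b$-invariant subspaces of $H_\bR$ are $0$, $\bR b$, $b^\perp$ and $H_\bR$.

Suppose that the line $\bR b$ is irrational, and let $\mathbf L'$ be the image of $\mathbf L$ in $\Sp$. The tangent space to the orbit $\mathbf L'b$ at $b$ is one of these four subspaces. It is not $b^\perp$, since the distribution $v\mapsto v^\perp$ has no integral hypersurface for $g\geq2$. It is not contained in $\bR b$, since then $\bR b$ would be the only $\mathbf L'$-invariant line and would be rational. Hence $\mathbf L'=\Sp$.

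If $\mathbf L=\mathbf G$, the orbit is dense and $V=\bC$. Otherwise $\mathfrak t=\bR$ and $\mathbf L$ is a Levi subgroup, whose unique fixed point $a_0\in H_\bR$ is rational. Since $\Sp_b$ fixes $a-a_0$, we have $a=a_0+sb$ with $s\in\bR$. Thus
\[
\mathbf L\tau=a_0+(s+i)(H_\bR\setminus\{0\}).
\]
The values of $\tau$ lie in $\frac1N\bZ+(s+i)\bR$ for some integer $N$. So $V=(s+i)\bR$, and $\mathbf L\tau$ is $\tau+U$ minus one point, as required.

Suppose finally that $\bR b$ is rational. If $\mathfrak t=0$, then $\Gamma b$ is discrete and $V=\bR$, and the claim is clear. Let $\mathfrak t=\bR$. The imaginary parts of the values of $\tau$ form a group $c\bZ$. The real values are generated by $\bZ+\Lambda$ and the values of $a$ on $\ker b\subset H_1(\Sigma;\bZ)$. If $a\in H_\bQ+\bR b$, then $A$ is discrete and there is nothing to prove.

Otherwise $A=\bR+ic\bZ$. The group $\mathbf S$ lies in the $\bQ$-group $\Sp_b\ltimes b^\perp$, so $\mathbf L=\mathbf S\ltimes U'$ with $U'$ equal to $0$, $\bR b$ or $b^\perp$. In the first two cases, $a$ would be a fixed point of $\mathbf L$ in $H_\bR/\bR b$. It would be the only one, since $\Sp_b$ fixes no nonzero vector in this quotient, and so it would be rational. This has been excluded. Hence $U'=b^\perp=U$.
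\end{proof}

\paragraph{Transfer to the foliation.}
Let $\TA^\circ(\mu)$ be the preimage of $\cA^\circ(\mu)$ in $\TA(\mu)$. We restrict $\THol$ to this set, where it is a submersion by (F3).

\begin{proof}[Proof of Theorem~\ref{T:closures}]
By Theorem~\ref{T:transfer}, the preimage of $L$ is $\THol^{-1}(M\tau)$. Since $\THol$ is open, the preimage of $\overline L$ is $\THol^{-1}(\overline{M\tau})$. The preimage of $\cA_G$ is $\THol^{-1}(H_A)$. Proposition~\ref{P:orbits} now gives (a). In the other cases it shows that $\overline L$ is open and closed in $\cA_G$. Since $\overline L$ is connected, this gives (b).

If $G$ is discrete, then $\overline L=L$ and ergodicity is trivial. Otherwise the resonant framings form a null subset of $\overline{M\tau}$. By Theorem~\ref{T:transfer}, a measurable union of leaves in $\overline L$ then corresponds, up to a null set, to a measurable $M$-invariant subset of $\overline{M\tau}$. By Proposition~\ref{P:orbits}, it is null or conull.
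\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:ergodic}]
The orbifold $\cA^\circ(\mu)$ is connected. Applying Theorem~\ref{T:closures} to a non-resonant framing with $G=\bC^*$ gives the first claim.

For real $\mu$, (F1) and (F2) show that each pointed Riemann surface carries exactly one affine structure with orders $\mu$ and real framing. So $\cA_{S^1}$ is the complement of a proper subvariety of $\mathcal M_{g,n}$, and is connected. Applying Theorem~\ref{T:closures} with $G=S^1$ gives the second claim.

If $\Lambda$ is dense, then $G=\bC^*$ for every framing, which gives the third.
\end{proof}

\end{document}
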